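\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}

\title{Simulating Majorana-Positive Fermions in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a classical randomized algorithm that approximates the partition function of every Majorana reflection positive Hamiltonian with a quadratic one-sided part and four-Majorana interaction vertices. The running time is polynomial in the number of modes, the inverse temperature, the coupling strengths, and the inverse relative error. The interaction graph is arbitrary. Ground energies and local thermal expectations can be estimated to inverse-polynomial precision as well. Examples include the spinless \(t\)--\(V\) model and the attractive Hubbard model with any number of flavors, at half filling on any bipartite graph. The restriction on the vertices is tight: doubling their rank makes the problem NP-hard.

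The algorithm is Anari's flip--repair walk, run on a skew-determinantal measure whose coordinates are tied together in pairs. We prove that it mixes in polynomial time whenever the states with two broken pairs have polynomially bounded relative weight. The proof evaluates a quadratic Pfaffian identity in an adaptively chosen product basis, in which two given conditional states have the same measurement statistics.
\end{abstract}

\section{Introduction}

Let \(\gamma_1,\ldots,\gamma_n,\eta_1,\ldots,\eta_n\) be the Majorana operators of \(n\) fermionic modes. They are Hermitian matrices on \(\C^{2^n}\) that square to the identity and anticommute pairwise. The \emph{reflection} \(\theta\) is the antilinear algebra automorphism that exchanges each \(\gamma_a\) with \(\eta_a\). A \emph{linear form} is an operator \(\sum_a u_a\gamma_a\) with complex coefficients, normalized so that \(\sum_a|u_a|\le1\). We call a Hermitian operator \emph{Majorana-positive} if it is presented as
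\begin{equation}\label{eq:H}
 H=K+\theta(K)-\sum_k J_k\,O_k\theta(O_k)-\ii\sum_k B_k\,\tilde\ell_k\theta(\tilde\ell_k).
\end{equation}
Here \(K=\sum_{a<b}K_{ab}\gamma_a\gamma_b\) is any quadratic operator, each vertex \(O_k=\ell_k\ell_k'\) is a product of two linear forms, each \(\tilde\ell_k\) is a linear form, and \(J_k,B_k\ge0\). All input numbers have rational real and imaginary parts.

These Hamiltonians are reflection positive in the sense of Jaffe and Pedrocchi \cite{JP}. They are important in computational physics because quantum Monte Carlo can be run on them without a sign problem \cite{HC,LJY15,Wei}. Li, Jiang, and Yao identified two fundamental symmetry classes with this property, the Kramers class and the Majorana class \cite{LJY16}, and \eqref{eq:H} describes the standard models of the second. Nonnegative weights make it possible to write down a Markov chain. They do not imply that any chain converges in polynomial time.

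Efficient classical algorithms were recently found for Hubbard models in the Kramers class \cite{RTPZ}. This paper treats the Majorana class. For an inverse temperature \(\beta>0\), let \(\Lambda\) be a positive integer with
\[
 \Lambda\ge\beta\Bigl(2\sum_{a<b}|K_{ab}|+\sum_kJ_k+\sum_kB_k\Bigr).
\]

\begin{theorem}[Main theorem]\label{thm:main}
Let \(H\) be Majorana-positive and let \(0<\eps<1\). There are randomized algorithms which, with probability at least \(3/4\), compute
\begin{enumerate}
\item[(a)] \(\tr e^{-\beta H}\) within a factor \(1\pm\eps\);
\item[(b)] \(\tr(Me^{-\beta H})/\tr e^{-\beta H}\) within additive error \(\eps\), for a given product \(M\) of \(\kappa\) Majorana operators.
\end{enumerate}
The running time is polynomial in \(n\), the input length, \(\Lambda\), and \(1/\eps\), with an additional factor \(2^{O(\kappa)}\) in (b).
\end{theorem}

The ground energy \(E_0\) satisfies \(e^{-\beta E_0}\le\tr e^{-\beta H}\le2^ne^{-\beta E_0}\). Taking \(\beta\) of order \(n/\eps\) therefore gives \(E_0\) within additive error \(\eps\), without any assumption on the spectral gap of \(H\). In terms of annihilation operators \(c_a\) and occupations \(n_a=c_a^*c_a\), the theorem contains the following case.

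\begin{corollary}[Lattice fermions]\label{cor:lattice}
Give each mode \(a\) a sign \(\chi_a=\pm1\). Theorem~\ref{thm:main} applies to
\[
 H=-\sum_{\chi_a=1,\ \chi_b=-1}t_{ab}(c_a^*c_b+c_b^*c_a)
 +\sum_{a<b}V_{ab}(n_a-\tfrac12)(n_b-\tfrac12)-\sum_ah_a\chi_a(n_a-\tfrac12)
\]
whenever the \(t_{ab}\) are real, \(\chi_a\chi_bV_{ab}\le0\), and \(h_a\ge0\).
\end{corollary}

With one mode per vertex of a bipartite graph, this is the repulsive spinless \(t\)--\(V\) model at the half-filling chemical potential. With several modes of the same sign per vertex, it is the attractive Hubbard model with any number of flavors, odd or even. Nearest-neighbor repulsion of any strength may be added.

The main ingredient is a mixing theorem that does not mention Hamiltonians. To sample Eulerian tours, Anari \cite{Anari} introduced the flip--repair walk for skew-determinantal measures \(\mu(S)\propto\pf(A_S)^2\), and proved a sharp bound on its spectral gap. A single such measure describes free fermions, and its normalizing constant is a determinant. Interactions appear when its coordinates are required to agree in pairs.

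Let \(A\) be a complex skew-symmetric matrix, indexed by \([2N]\) followed by a set \(F\) of even size, and let \(\lambda_1,\ldots,\lambda_{2N}\ge0\). A \emph{Pfaffian weight} is a function
\begin{equation}\label{eq:w}
 w(S)=|\pf(A_{S\cup F})|^2\prod_{j\in S}\lambda_j,\qquad S\subseteq[2N].
\end{equation}
The \(i\)th \emph{pair} is \(\{2i-1,2i\}\). It is \emph{broken} in \(S\) if exactly one of its elements lies in \(S\). A set is \emph{closed} if it has no broken pair. Let \(W_k\) be the total weight of the sets with \(k\) broken pairs, and assume \(W_0>0\). The \emph{paired measure} \(\pi\) is \(w/W_0\) on the closed sets, and the \emph{defect ratio} is
\[
 \rho=(W_0+W_2)/W_0.
\]
The normalized pointwise product of two skew-determinantal measures is one example: put one matrix on the odd coordinates and the other on the even coordinates.

The \emph{paired flip--repair walk} moves on the sets of positive weight with zero or two broken pairs. Write \(S\oplus j\) for \(S\triangle\{j\}\). From \(S\), pick \(j\in[2N]\) uniformly and let \(Y=S\oplus j\). If \(Y\) has three broken pairs, stay at \(S\). Otherwise move to \(Y\oplus k\), where \(k\in[2N]\) is drawn with probability proportional to \(w(Y\oplus k)\). The \emph{return chain} \(Q\) records the successive visits of this walk to closed sets.

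\begin{theorem}[Paired flip--repair mixing]\label{thm:mixing}
For every Pfaffian weight with \(W_0>0\), every initial distribution \(\nu\le R\pi\), and every \(t\ge1\),
\[
 \|\nu Q^t-\pi\|_{\mathrm{TV}}\le R\sqrt{N(N+\rho)/t}.
\]
These \(t\) returns take at most \(R\rho t\) steps of the walk in expectation.
\end{theorem}

\paragraph{From fermions to pairs.}
A Trotter expansion writes the partition function, up to a small error, as a sum over the set of interaction vertices that occur. By reflection symmetry, each term is the squared modulus of a free-fermion trace, and that trace is a Pfaffian. A vertex \(\ell_k\ell_k'\) inserts two linear forms at once, so it is a pair. A broken pair inserts only one. Two such insertions are two bounded operators inside a thermal trace, and H\"older's inequality gives \(\rho=O(N^2)\) at every temperature.

\paragraph{Mixing.}
Theorem~\ref{thm:mixing} is an analogue of the theorem of Jerrum and Sinclair on perfect and near-perfect matchings \cite{JS}. Their canonical paths exchange parts of two matchings, which preserves the product of the two weights. Pfaffian weights do not factor in this way.

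We compare two copies of the system algebraically. Fix a pair, and let \(\psi_0,\psi_1\) be the vectors of Pfaffians of the closed sets in which that pair is absent or present. Wick's relation expresses \(\psi_0\otimes\psi_1-\psi_1\otimes\psi_0\) as a sum with one term for each other pair. Each term changes sign when its pair is swapped between the two copies. All these terms therefore vanish when both copies are tested against the same product vector. The cancellation survives when one copy is multiplied by a test function, at the cost of an error bounded by the Dirichlet form.

In the standard basis this may give no information, since \(\psi_0\) and \(\psi_1\) can have disjoint supports. However, there is always an orthonormal basis of product vectors in which the two normalized vectors have coordinates of equal modulus. In that basis the identity bounds the difference between the two conditional means of the test function. The basis is used only in the analysis.

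\paragraph{Related work.}
The squared-Pfaffian form of the weights is known from work on the sign problem \cite{HC,LJY15,Wei}, and worm updates have been used in simulations of the \(t\)--\(V\) model \cite{WCT}. The plan of discretizing imaginary time and then bounding a two-defect ratio follows Bravyi and Gosset \cite{BG}, who reduced a family of quantum ferromagnets to matchings.

Approximation schemes for the common bases of two matroids were found by OpenAI \cite{OAIbases} and by Chen and Liu \cite{CL}. Chen and Liu treat convolutions of log-concave measures, with applications to quantum spin systems. Their hypothesis fails for Pfaffian weights already at the generating polynomial \(1+z_1z_2\). The scheme for perfect matchings in general graphs \cite{OAIpm,LM} needs no bound on the defect ratio, but it relies on exchanges of alternating cycles.

For fermions, the closest results are those of Rayudu, Takahashi, Parekh, and Zhao on Hubbard models with Kramers symmetry \cite{RTPZ}, and of Yang et al.\ on ground energies with conjugate-pair orbital interactions \cite{Yang}. The ordinary two-flavor Hubbard model, in its sign-free regimes, lies in both symmetry classes, and we claim no novelty for it. We do not treat Kramers models with general spin--orbit coupling. Other efficient algorithms assume weak interactions \cite{HZL} or an impurity of bounded size \cite{JJPRZ}. To our knowledge, no polynomial-time algorithm was known for the class \eqref{eq:H}, or for the \(t\)--\(V\) model on the square lattice at arbitrary coupling and temperature.

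The product basis comes from the argument by which Walgate, Short, Hardy, and Vedral distinguish two orthogonal states with local measurements \cite{WSHV}. Gupta, He, and O'Donnell use similar adaptive bases for state certification \cite{GHO}. Restricted Poincar\'e inequalities, which control only part of an enlarged state space, appear in \cite{CVY}, and the strategy of comparing conditional means one pair at a time is close to \cite{OAIbases}. The new step here is Lemma~\ref{lem:transport}, which combines the product basis with Wick's relation.

\paragraph{Provenance.}
This manuscript and its proofs were produced by an AI system, starting from \cite{Anari}.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects the algebraic facts we need. Section~\ref{sec:traces} represents thermal traces by paired measures. Section~\ref{sec:walk} proves Theorem~\ref{thm:mixing}. Section~\ref{sec:anneal} gives the algorithm for Hamiltonians in a reduced form, and Section~\ref{sec:ghost} completes the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:lattice}. Section~\ref{sec:limits} contains the hardness result and a conjecture.

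\section{Preliminaries}\label{sec:prelim}

\paragraph{The Majorana algebra.}
Let \(\tau=2^{-n}\tr\). Every nonempty product of distinct Majorana operators has trace zero. Hence, if \(X,X'\) are polynomials in the \(\gamma_a\), then
\begin{equation}\label{eq:factor}
 \tau\bigl(X\theta(X')\bigr)=\tau(X)\overline{\tau(X')}.
\end{equation}
The operators \(X\) and \(\theta(X')\) commute if either polynomial is even, and anticommute if both are odd. The reflection commutes with adjoints and preserves the operator norm \(\|\cdot\|\). Linear forms have norm at most one.

\paragraph{Pfaffians.}
We write \(A_S\) for a principal submatrix. The empty Pfaffian is \(1\), and Pfaffians of odd order are \(0\). For linear forms \(\ell_1,\ldots,\ell_k\), Wick's theorem states that
\begin{equation}\label{eq:wick}
 \tau(\ell_1\cdots\ell_k)=\pf(G),\qquad G_{ab}=-G_{ba}=\tau(\ell_a\ell_b)\quad(a<b).
\end{equation}
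For odd \(k\) both sides vanish. For even \(k\), move \(\ell_1\) to the right end using \(\ell\ell'+\ell'\ell=2\tau(\ell\ell')\), and use cyclicity of the trace. The result is the expansion of the Pfaffian along its first row.

We also need the classical quadratic relation among principal Pfaffians \cite{DW,Knuth}. Put \(\operatorname{sg}(Y,j)=(-1)^{|\{k\in Y:\,k<j\}|}\).

\begin{lemma}[Wick's relation]\label{lem:wick}
For every skew-symmetric \(A\) and all index sets \(Y,Y'\),
\[
 \sum_{j\in Y\triangle Y'}\operatorname{sg}(Y,j)\operatorname{sg}(Y',j)\pf(A_{Y\oplus j})\pf(A_{Y'\oplus j})=0.
\]
\end{lemma}

\begin{proof}
In the exterior algebra, let \(\Psi=\sum_S\pf(A_S)e_S=\exp(\sum_{j<k}A_{jk}e_j\wedge e_k)\). Let \(\epsilon_j\) be left multiplication by \(e_j\), and let \(\iota_j\) be the corresponding contraction. Then \(\iota_j\Psi=\sum_kA_{jk}\epsilon_k\Psi\), so
\[
 \sum_j(\epsilon_j\Psi\otimes\iota_j\Psi+\iota_j\Psi\otimes\epsilon_j\Psi)
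 =\sum_{j,k}(A_{jk}+A_{kj})\,\epsilon_j\Psi\otimes\epsilon_k\Psi=0.
\]
Take the coefficient of \(e_Y\otimes e_{Y'}\).
\end{proof}

\paragraph{Thermal traces.}
For Hermitian \(H\) and arbitrary matrices \(M_0,\ldots,M_L\), H\"older's inequality for Schatten norms gives
\begin{equation}\label{eq:holder}
 \bigl|\tau\bigl(M_0\,e^{-H/L}M_1\cdots e^{-H/L}M_L\bigr)\bigr|\le\tau(e^{-H})\prod_{t=0}^L\|M_t\|.
\end{equation}

\paragraph{Dirichlet forms.}
If a kernel \(P\) is reversible with respect to \(\mu\), we write \(\cE_P(f)=\langle f,(I-P)f\rangle_\mu\). Test functions are real valued.

\section{Thermal Traces as Paired Skew-Determinantal Measures}\label{sec:traces}

Call an instance \emph{reduced} if \(\beta=1\), there are no terms \(B_k\), and both \(K\) and
\[
 V=\sum_{k=1}^mJ_kO_k\theta(O_k)
\]
are Hermitian. We may assume \(m\ge1\) by adding a term with \(J_k=0\). Section~\ref{sec:ghost} brings every instance to this form. For \(0\le s\le1\), put
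\[
 H_s=K+\theta(K)-sV,\qquad Z(s)=\tau(e^{-H_s}).
\]
Fix an accuracy \(0<\xi\le1/2\), and let \(L=\lceil8\Lambda^2/\xi\rceil\). Taking products in a fixed order, define
\[
 U=\prod_{a<b}\Bigl(1-\frac{K_{ab}}L\gamma_a\gamma_b\Bigr),\qquad
 T_s=U\theta(U)\prod_{k=1}^m\Bigl(1+\frac{sJ_k}LO_k\theta(O_k)\Bigr).
\]

We now build a weight on \(N=r+Lm\) pairs. Each coordinate \(j\) carries a linear form and an activity \(\lambda_j\le1\). The first \(r\ge0\) pairs are \emph{probes}. They carry arbitrary linear forms, have activities \(1\), and are needed only for Theorem~\ref{thm:main}(b). They are followed by \(L\) blocks of \(m\) \emph{interaction pairs}. In each block, the \(k\)th pair carries the forms \(\ell_k,\ell_k'\) and the activities \(sJ_k/L\) and \(1\).

For \(S\subseteq[2N]\), let \(X_S\) be the product, in increasing order, of the forms carried by \(S\), with a factor \(U\) inserted at the start of every block. Set
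\[
 w_s(S)=|\tau(X_S)|^2\prod_{j\in S}\lambda_j.
\]

\begin{theorem}[Paired representation]\label{thm:rep}
The function \(w_s\) is a Pfaffian weight. For rational \(s\), both \(\tau(X_S)\) and \(w_s(S)\) can be computed exactly in time polynomial in \(n\), \(N\), and the bit length of the data. Moreover:
\begin{enumerate}
\item[(a)] \(|\tau(MT_s^L)-\tau(Me^{-H_s})|\le\xi\|M\|Z(s)\) for every matrix \(M\).
\item[(b)] The closed sets containing no probe have total weight \(\tau(T_s^L)\ge Z(s)/2\).
\item[(c)] \(W_0\le2^{r+1}Z(s)\) and \(\rho\le2^{r+3}N^2\).
\end{enumerate}
\end{theorem}

\begin{proof}
For every factor of every copy of \(U\), introduce two consecutive extra indices at its position in the product. They carry the forms \(-K_{ab}\gamma_a/L\) and \(\gamma_b\). Let \(F\) be the set of extra indices, and let \(G\) be the matrix in \eqref{eq:wick} for the full list of forms. Expanding the copies of \(U\) gives
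\[
 \tau(X_S)=\sum_{F'}\pf(G_{S\cup F'}),
\]
where \(F'\) ranges over unions of extra pairs. Form \(A\) from \(G\) by adding \(1\) to entry \((j,j+1)\), and \(-1\) to entry \((j+1,j)\), for each extra pair \(\{j,j+1\}\). A Pfaffian is affine in its \((j,j+1)\) entry. The coefficient is the Pfaffian with these two indices deleted, with sign \(+\) because they are adjacent. Thus the last sum equals \(\pf(A_{S\cup F})\). Moving the extra pairs to the end of the order is an even permutation of \(S\cup F\). This gives the form \eqref{eq:w}. Pfaffians over \(\mathbb Q(\ii)\) are computable in polynomial time by elimination.

For (a), put \(x=\Lambda/L\le1/16\). The matrix \(T_s\) is a product of factors \(1+C_j\) with \(\sum_jC_j=-H_s/L\) and \(\sum_j\|C_j\|\le x\). Both \(T_s\) and \(e^{-H_s/L}\) are therefore within \(e^x-1-x\le x^2\) of \(1-H_s/L\). It follows that
\[
 T_s=e^{-H_s/L}(1+E),\qquad\|E\|\le2x^2e^x\le4x^2\le\frac{\xi}{2L}.
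\]
Expand \(T_s^L\) in powers of \(E\) and apply \eqref{eq:holder} to each term. The error in (a) is at most \((e^{\xi/2}-1)\|M\|Z(s)\le\xi\|M\|Z(s)\).

For (b), equation \eqref{eq:factor} gives \(|\tau(X_S)|^2=\tau(X_S\theta(X_S))\). Write \(X_S=x_1x_2\cdots\), with one factor for each pair and one for each copy of \(U\). If \(S\) is closed, all these factors are even, so
\begin{equation}\label{eq:interleave}
 X_S\theta(X_S)=x_1\theta(x_1)\,x_2\theta(x_2)\cdots.
\end{equation}
Summing over the two closed states of each interaction pair, with their activities, produces \(T_s^L\). The lower bound follows from (a).

For (c), sum over the probes as well. This gives \(W_0=\tau(M_0T_s^L)\), where \(M_0\) is a product of \(r\) factors of norm at most \(2\). By (a) and \eqref{eq:holder}, \(W_0\le2^{r+1}Z(s)\).

Next fix two broken pairs and the element present in each. There are \(2N(N-1)\) such choices. Exactly two of the factors \(x_j\) are now odd, so \eqref{eq:interleave} holds with an overall minus sign. Sum over the closed states of all the other pairs. Up to this sign, the total weight is the normalized trace of the product \(M_0T_s^L\) with two of its pair factors replaced. Each replacement has the form \(\lambda_j\ell\theta(\ell)\), and so has norm at most one.

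The probe part still has norm at most \(2^r\). At most two of the \(L\) blocks are modified. A modified block has norm at most \(e^x\), so it equals \(e^{-H_s/L}M'\) with \(\|M'\|\le e^{2x}\). By \eqref{eq:holder}, the total weight for this choice is at most
\[
 2^re^{4x}e^{\xi/2}Z(s)\le2^{r+1}Z(s).
\]
Since \(W_0\ge Z(s)/2\), we obtain \(\rho\le1+2^{r+3}N(N-1)\le2^{r+3}N^2\).
\end{proof}

\section{The Paired Flip--Repair Walk}\label{sec:walk}

In this section \(w\) is an arbitrary Pfaffian weight with \(W_0>0\). After multiplying row and column \(j\) of \(A\) by \(\sqrt{\lambda_j}\), we have
\[
 w(S)=|\psi(S)|^2,\qquad\psi(S)=\pf(A_{S\cup F}).
\]
Theorem~\ref{thm:mixing} will follow from a weak form of the Poincar\'e inequality.

\begin{theorem}[Covariance inequality]\label{thm:cov}
For all functions \(f,g\) on the support of \(\pi\) with \(0\le g\le1\),
\[
 \Cov_\pi(f,g)^2\le N(N+\rho)\,\cE_Q(f).
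\]
\end{theorem}

The proof reveals the pairs one at a time. Conditioning can increase the defect ratio, but the bounds for the conditioned measures are summed by Cauchy--Schwarz, so that only the original ratio \(\rho\) remains. This is needed for our application, because Theorem~\ref{thm:rep} says nothing about conditioned measures.

\subsection{The Return Chain}

Let \(P\) be the kernel of the walk, and let \(\mu=w/(W_0+W_2)\) on its state space. If \(Y\) has one broken pair, then every neighbor \(Y\oplus j\) has zero or two. For a function \(f\) on the state space, define
\[
 C(Y)=\sum_jw(Y\oplus j),\qquad
 f_Y=\frac1{C(Y)}\sum_jw(Y\oplus j)f(Y\oplus j),
\]
\[
 D_f(Y)=\sum_jw(Y\oplus j)\bigl(f(Y\oplus j)-f_Y\bigr)^2.
\]
We set \(f=0\) on sets of weight zero, and \(f_Y=0\) when \(C(Y)=0\). Sums over \(Y\) range over the sets with one broken pair.

\begin{lemma}[Energy of the return chain]\label{lem:return}
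The kernel \(Q\) is reversible with respect to \(\pi\) and positive semidefinite. Starting from \(\pi\), one return takes at most \(\rho\) steps in expectation. Every function \(f\) on the support of \(\pi\) has an extension to the state space of \(P\) such that
\[
 \sum_YD_f(Y)=2NW_0\,\cE_Q(f).
\]
\end{lemma}

\begin{proof}
Put \(W=W_0+W_2\). A move from \(S\) to \(S'\) through \(Y\) contributes \(w(S)w(S')/(2NWC(Y))\) to \(\mu(S)P(S,S')\). For each \(Y\), this is a positive semidefinite matrix of rank one. Rejected flips contribute a nonnegative diagonal matrix. Thus \(P\) is reversible and positive semidefinite, and
\begin{equation}\label{eq:energy}
 \cE_P(f)=\frac1{2NW}\sum_YD_f(Y).
\end{equation}
Split \(P\) into blocks according to the number of broken pairs. Then
\[
 Q=P_{00}+\sum_{k\ge0}P_{02}P_{22}^kP_{20},
\]
and each term is self-adjoint and positive semidefinite. By Kac's formula, the expected return time from \(\pi\) equals \(\rho\) times the \(\mu\)-mass of the states that communicate with a closed state. It is therefore at most \(\rho\).

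Extend \(f\) by its expected value at the first closed state visited, and by zero on communicating classes with no closed state. Then \((I-P)f\) equals \((I-Q)f\) on closed states and vanishes elsewhere. Hence \(W\cE_P(f)=W_0\cE_Q(f)\), and \eqref{eq:energy} finishes the proof.
\end{proof}

\subsection{Balanced Product Bases}

Identify \((\C^2)^{\otimes d}\) with the functions on \(\{0,1\}^d\). A \emph{product vector} has the form \(y(\sigma)=\prod_ky_k(\sigma_k)\). The next lemma is a version of the construction in \cite{WSHV}.

\begin{lemma}[Zero diagonal]\label{lem:basis}
Let \(M\) be a Hermitian operator on \((\C^2)^{\otimes d}\) with trace zero. There is an orthonormal basis of product vectors \(y\) with \(y^*My=0\) for every \(y\).
\end{lemma}

\begin{proof}
We use induction on \(d\). The case \(d=0\) is trivial. For \(d\ge1\), take the partial trace of \(M\) over all factors but the first. This is a \(2\times2\) Hermitian matrix with opposite eigenvalues. If \(v_+,v_-\) are orthonormal eigenvectors, it has zero diagonal in the basis \(u_\pm=(v_+\pm v_-)/\sqrt2\). So the compression of \(M\) to each of the two subspaces \(u_\pm\otimes(\C^2)^{\otimes(d-1)}\) has trace zero. Apply the induction hypothesis to each compression separately.
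\end{proof}

\subsection{Transport across One Pair}

A \emph{history} is a string \(\alpha\in\{0,1\}^{i-1}\), where \(1\le i\le N\). A set \emph{extends} \(\alpha\) if, for every \(k<i\), it contains both elements of pair \(k\) when \(\alpha_k=1\) and neither when \(\alpha_k=0\). For a history \(\alpha\) and a function \(f\) on the state space, define the following quantities.
\begin{itemize}
\item \(z_0\) and \(z_1\) are the weights of the closed sets extending \(\alpha\) in which pair \(i\) is absent and present, respectively. The corresponding weighted means of \(f\) are \(f_0\) and \(f_1\).
\item \(\omega\) is the weight of the sets extending \(\alpha\) that have two broken pairs, one of which is pair \(i\).
\item \(D\) is the sum of \(D_f(Y)\) over the sets \(Y\) extending \(\alpha\) whose only broken pair is pair \(i\).
\end{itemize}

\begin{lemma}[Transport inequality]\label{lem:transport}
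If \(z_0,z_1>0\), then
\[
 z_0z_1(f_0-f_1)^2\le(z_0+z_1+2\omega)\,D.
\]
\end{lemma}

\begin{proof}
Let \(\sigma=(\sigma_{i+1},\ldots,\sigma_N)\in\{0,1\}^{N-i}\) specify which of the later pairs are present. Let \(Y_\sigma\) be the set that extends \(\alpha\), follows \(\sigma\), and meets pair \(i\) in \(\{2i-1\}\). Define \(Y'_\sigma\) in the same way, with \(\{2i\}\) in place of \(\{2i-1\}\). Put \(\phi(S)=f(S)\psi(S)\). Let \(\psi_0(\sigma),\psi_1(\sigma)\) be the values of \(\psi\) on the closed sets given by \(\alpha\) and \(\sigma\), with pair \(i\) absent and present. Define \(\phi_0,\phi_1\) likewise. Then
\begin{equation}\label{eq:means}
 \|\psi_c\|^2=z_c,\qquad\psi_c^*\phi_c=z_cf_c\qquad(c=0,1).
\end{equation}

\emph{Step 1: a matrix of low rank.} For \(2i-1\le j\le2N\) and \(c\in\{0,1\}\), define vectors indexed by \(\sigma\):
\begin{align*}
 p_{jc}(\sigma)&=\mathbf 1\bigl[|Y_\sigma\cap\{j\}|=c\bigr]\operatorname{sg}(Y_\sigma,j)\,
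 \bigl(f(Y_\sigma\oplus j)-f_{Y_\sigma}\bigr)\psi(Y_\sigma\oplus j),\\
 q_{jc}(\sigma)&=\mathbf 1\bigl[|Y'_\sigma\cap\{j\}|\ne c\bigr]\operatorname{sg}(Y'_\sigma,j)\,\psi(Y'_\sigma\oplus j).
\end{align*}
They satisfy
\begin{equation}\label{eq:norms}
 \sum_{j,c}\|p_{jc}\|^2\le D,\qquad\sum_{j,c}\|q_{jc}\|^2\le z_0+z_1+2\omega.
\end{equation}
The first bound follows from the definition of \(D_f\). For the second, every set \(Y'_\sigma\oplus j\) is counted by \(z_0\), \(z_1\), or \(\omega\). A closed set arises from exactly one \((\sigma,j)\), and a set with two broken pairs arises from at most two.

Let \(\Theta(\sigma,\sigma')=\sum_{j,c}p_{jc}(\sigma)q_{jc}(\sigma')\). The indicators restrict this sum to \(j\in Y_\sigma\triangle Y'_{\sigma'}\). By Lemma~\ref{lem:wick}, applied to \(Y_\sigma\cup F\) and \(Y'_{\sigma'}\cup F\), the terms containing \(f_{Y_\sigma}\) add up to zero. The symmetric difference is the union of pair \(i\) and the pairs \(k\) with \(\sigma_k\ne\sigma'_k\). The product of the two signs is therefore \(+1\) for odd \(j\) and \(-1\) for even \(j\). Grouping the terms by pair gives
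\begin{equation}\label{eq:Theta}
 \Theta(\sigma,\sigma')=\phi_0(\sigma)\psi_1(\sigma')-\phi_1(\sigma)\psi_0(\sigma')+\sum_{k>i}\Delta_k(\sigma,\sigma').
\end{equation}
Here \(\Delta_k(\sigma,\sigma')=0\) if \(\sigma_k=\sigma'_k\), and otherwise
\[
 \Delta_k(\sigma,\sigma')=\phi\bigl(Y_\sigma\oplus(2k-1)\bigr)\,\psi\bigl(Y'_{\sigma'}\oplus(2k-1)\bigr)
 -\phi(Y_\sigma\oplus2k)\,\psi(Y'_{\sigma'}\oplus2k).
\]

\emph{Step 2: cancellation on product vectors.} For a product vector \(y\), write
\[
 v[y]=y^*v,\qquad
 \Theta[y]=\sum_{\sigma,\sigma'}\overline{y(\sigma)y(\sigma')}\,\Theta(\sigma,\sigma').
\]
Suppose \(\sigma_k\ne\sigma'_k\), and exchange these two bits. This toggles both elements of pair \(k\) in both \(Y_\sigma\) and \(Y'_{\sigma'}\). The two products in \(\Delta_k\) trade places, so \(\Delta_k\) changes sign. The factor \(y(\sigma)y(\sigma')\) is unchanged, because \(y\) is a product vector. Thus \(\Delta_k\) contributes nothing to \(\Theta[y]\). Comparing \eqref{eq:Theta} with the definition of \(\Theta\), we get
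\begin{equation}\label{eq:diagonal}
 \phi_0[y]\psi_1[y]-\phi_1[y]\psi_0[y]=\Theta[y]=\sum_{j,c}p_{jc}[y]\,q_{jc}[y].
\end{equation}

\emph{Step 3: the choice of basis.} Apply Lemma~\ref{lem:basis} to \(\psi_0\psi_0^*/z_0-\psi_1\psi_1^*/z_1\). For every \(y\) in the resulting basis,
\[
 a_y:=\frac{|\psi_0[y]|^2}{z_0}=\frac{|\psi_1[y]|^2}{z_1}.
\]
By \eqref{eq:means} and Parseval's identity, \(f_c=\sum_{y:\,a_y>0}a_y\,\phi_c[y]/\psi_c[y]\). The first equality in \eqref{eq:diagonal} then gives
\[
 f_0-f_1=\sum_{y:\,a_y>0}\frac{a_y\,\Theta[y]}{\psi_0[y]\psi_1[y]}.
\]
Each denominator has modulus \(a_y\sqrt{z_0z_1}\). By the second equality in \eqref{eq:diagonal}, Cauchy--Schwarz, and Parseval's identity,
\[
 \sqrt{z_0z_1}\,|f_0-f_1|\le\sum_y\sum_{j,c}|p_{jc}[y]|\,|q_{jc}[y]|
 \le\Bigl(\sum_{j,c}\|p_{jc}\|^2\Bigr)^{1/2}\Bigl(\sum_{j,c}\|q_{jc}\|^2\Bigr)^{1/2}.
\]
Now use \eqref{eq:norms}.
\end{proof}

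\subsection{From Transport to Mixing}

\begin{proof}[Proof of Theorem~\ref{thm:cov}]
Extend \(f\) as in Lemma~\ref{lem:return}. Reveal the pairs of a sample from \(\pi\) in order. Since martingale increments are orthogonal,
\[
 \Cov_\pi(f,g)=\frac1{W_0}\sum_\alpha\frac{z_0z_1}{z_0+z_1}(f_0-f_1)(g_0-g_1).
\]
The sum is over the histories of all lengths with \(z_0z_1>0\), and each quantity in a summand depends on \(\alpha\). We have \(|g_0-g_1|\le1\) and \(\sqrt{z_0z_1}\le(z_0+z_1)/2\). Lemma~\ref{lem:transport} and Cauchy--Schwarz give
\[
 \Cov_\pi(f,g)^2\le\frac1{4W_0^2}\Bigl(\sum_\alpha(z_0+z_1+2\omega)\Bigr)\Bigl(\sum_\alpha D\Bigr).
\]
A closed set extends \(N\) histories. A set with broken pairs is counted for at most one history, which is determined by its first broken pair. So the first sum is at most \(NW_0+2W_2\), and the second is at most \(\sum_YD_f(Y)=2NW_0\cE_Q(f)\). The right-hand side is thus at most \(N(N/2+W_2/W_0)\,\cE_Q(f)\).
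\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Let \(g=\nu/\pi\), so that \(0\le g\le R\), and put \(u=Q^t(g-1)\). By reversibility, \(1+u\) is the density of \(\nu Q^t\). Theorem~\ref{thm:cov} gives
\[
 \|u\|_\pi^2=\Cov_\pi(Q^tu,g)\le R\sqrt{N(N+\rho)\,\cE_Q(Q^tu)}.
\]
The spectrum of \(Q\) lies in \([0,1]\), where \(x^{2t}(1-x)\le1/t\). Hence \(\cE_Q(Q^tu)\le\|u\|_\pi^2/t\), and so \(\|u\|_\pi\le R\sqrt{N(N+\rho)/t}\). This bounds the total variation distance.

Finally, \(\nu Q^k\le R\pi\) for every \(k\). By Lemma~\ref{lem:return}, each return takes at most \(R\rho\) steps in expectation.
\end{proof}

\section{Implementing the Algorithm}\label{sec:anneal}

Theorem~\ref{thm:mixing} needs a warm start. We obtain one in the usual way, by raising the interaction strength in small steps. Consider a reduced instance, with the notation of Section~\ref{sec:traces}. Put
\[
 k_*=N\Lambda,\qquad s_k=(1+1/N)^{k-k_*}\quad(0\le k\le k_*).
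\]
Then \(s_0\le1/\Lambda\) and \(s_{k_*}=1\). Let \(\pi_k\) be the paired measure of \(w_{s_k}\), and let \(W^{(k)}\) be its normalizing constant. All the \(\pi_k\) have the same support. If \(v(S)\le N\) denotes the number of interaction pairs in a closed set \(S\), then
\begin{equation}\label{eq:ratio}
 \frac{W^{(k-1)}}{W^{(k)}}=\E_{\pi_k}\bigl[(1+1/N)^{-v(S)}\bigr]\ge\frac1e,
 \qquad\text{and hence}\qquad\pi_{k-1}\le e\,\pi_k.
\end{equation}
The weight \(w(\varnothing)=\tau(T_0^L)\) does not depend on \(s\), and is at least \(Z(0)/2\). Also \(Z(s_0)\le e^{s_0\|V\|}Z(0)\le eZ(0)\). Theorem~\ref{thm:rep}(c) therefore gives
\begin{equation}\label{eq:start}
 \pi_0(\varnothing)\ge2^{-r-4}.
\end{equation}

\begin{lemma}[Sampler]\label{lem:sampler}
For every \(k\le k_*\) and \(0<\zeta<1\), one can sample from a distribution within total variation distance \(\zeta\) of \(\pi_k\). The worst-case time is polynomial in \(n\), \(N\), \(\Lambda\), \(2^r\), \(1/\zeta\), and the input length.
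\end{lemma}

\begin{proof}
Set
\[
 R=2^{r+4},\qquad\bar\rho=2^{r+3}N^2,\qquad\delta=\frac{\zeta}{3(k_*+1)},\qquad
 t=\bigl\lceil R^2N(N+\bar\rho)/\delta^2\bigr\rceil.
\]
Stage \(j\) runs the walk for \(w_{s_j}\) until its \(t\)th return and outputs the current state. If this takes more than \(R\bar\rho t/\delta\) steps, the stage stops and outputs \(\varnothing\). Suppose its input law is at most \(R\pi_j\). By Theorem~\ref{thm:mixing} and Markov's inequality, its output law is then within \(2\delta\) of \(\pi_j\).

Start at \(\varnothing\) and run stages \(0,\ldots,k\). By \eqref{eq:start} and \eqref{eq:ratio}, the hypothesis on the input law holds for the point mass at \(\varnothing\) in stage \(0\), and for \(\pi_{j-1}\) in stage \(j\). Each stage is a Markov kernel, so it does not increase the total variation error of its input. The final error is at most \(2(k+1)\delta\le2\zeta/3\).

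A step of the walk evaluates at most \(2N\) Pfaffians. Rounding its transition probabilities to polynomially many bits adds at most \(\zeta/3\) to the total error.
\end{proof}

\begin{theorem}[Reduced instances]\label{thm:reduced}
For reduced instances, Theorem~\ref{thm:main}(a) holds. So does Theorem~\ref{thm:main}(b) for \(M=\Gamma\theta(\Gamma')\), where \(\Gamma\) and \(\Gamma'\) are even monomials in the \(\gamma_a\).
\end{theorem}

\begin{proof}
For (a), take \(r=0\) and \(\xi=\eps/4\). By Theorem~\ref{thm:rep}, \(2^nW^{(k_*)}\) is within a factor \(1\pm\eps/4\) of \(\tr e^{-H}\). Moreover,
\[
 \frac{w(\varnothing)}{W^{(k_*)}}=\pi_0(\varnothing)\prod_{k=1}^{k_*}\frac{W^{(k-1)}}{W^{(k)}}.
\]
The number \(w(\varnothing)\) is computed exactly. By \eqref{eq:ratio} and \eqref{eq:start}, each of the \(k_*+1\) factors on the right is at least \(1/16\), and is the mean of an explicit \([0,1]\)-valued function under some \(\pi_k\). Average polynomially many independent samples from Lemma~\ref{lem:sampler}, with inverse-polynomial \(\zeta\). By Hoeffding's inequality, with probability at least \(3/4\) every factor is estimated within relative error \(\eps/(8(k_*+1))\). The resulting estimate of \(\tr e^{-H}\) has relative error at most \(\eps\).

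For (b), we may assume that \(\Gamma\) and \(\Gamma'\) are not both empty. Take \(\xi=\eps/8\). Use \(r=\kappa/2\) probes, carrying the factors of \(\Gamma\) followed by those of \(\Gamma'\). For a closed set \(S\), let \(S^\circ\) be its set of interaction coordinates, and put
\[
 a=\tau(\Gamma X_{S^\circ}),\qquad a'=\tau(\Gamma'X_{S^\circ}).
\]
Define \(g(S)=a\overline{a'}/(|a|^2+|a'|^2)\) if the probes in \(S\) are exactly those of \(\Gamma\) or exactly those of \(\Gamma'\), and \(g(S)=0\) otherwise. On the support of \(\pi_{k_*}\), this is well defined and \(|g|\le1/2\).

For fixed \(S^\circ\), the two relevant sets have combined weight \((|a|^2+|a'|^2)\prod_{j\in S^\circ}\lambda_j\). Summing over \(S^\circ\), and using \eqref{eq:factor} and \eqref{eq:interleave}, gives
\[
 \E_{\pi_{k_*}}[g]=\frac{\tau(MT_1^L)}{W^{(k_*)}},\qquad
 \pi_{k_*}(\text{no probe is present})=\frac{\tau(T_1^L)}{W^{(k_*)}}\ge2^{-r-2}.
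\]
By Theorem~\ref{thm:rep}(a), the quotient of these two numbers is within \(2\xi/(1-\xi)\le\eps/2\) of the thermal expectation of \(M\). It suffices to estimate both to additive error \(2^{-r-6}\eps\), which Lemma~\ref{lem:sampler} allows in the stated time.
\end{proof}

\section{A Standard Ghost Reduction}\label{sec:ghost}

It remains to remove the terms \(B_k\) and to make the quadratic and quartic parts separately Hermitian. The first task uses a fermionic version of the ghost spin that represents a magnetic field in the Ising model \cite{Griffiths}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Absorb \(\beta\) into \(K\), the \(J_k\), and the \(B_k\). Write \(H=H_{\mathrm e}+H_{\mathrm o}\), where \(H_{\mathrm o}=-\ii\sum_kB_k\tilde\ell_k\theta(\tilde\ell_k)\). Add a mode with Majorana operators \(\gamma_0,\eta_0\). The operator \(\Pi=\ii\gamma_0\eta_0\) is a Hermitian involution that commutes with all the old operators. Define the Hermitian operator
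\[
 H'=H_{\mathrm e}+H_{\mathrm o}\Pi=H_{\mathrm e}-\sum_kB_k\,(\tilde\ell_k\gamma_0)\,\theta(\tilde\ell_k\gamma_0).
\]
It has the form \eqref{eq:H} without the last sum, and
\[
 e^{-H'}=\frac{1+\Pi}2\,e^{-(H_{\mathrm e}+H_{\mathrm o})}+\frac{1-\Pi}2\,e^{-(H_{\mathrm e}-H_{\mathrm o})}.
\]
The linear automorphism \(\eta_a\mapsto-\eta_a\) of the old algebra preserves traces and adjoints. It fixes \(H_{\mathrm e}\) and negates \(H_{\mathrm o}\). This shows that both parts are Hermitian, as used above, and that \(\tau(e^{-H'})=\tau(e^{-H})\). Here and below each trace is normalized in its own space.

Every Majorana monomial has the form \(M=\pm\Gamma\theta(\Gamma')\). If its total degree is odd, its thermal expectation is zero, because \(H\) is even. If \(\Gamma\) and \(\Gamma'\) are both even, the same automorphism gives \(\tau(Me^{-H})=\tau(Me^{-H'})\). If both are odd, it gives \(\tau(Me^{-H})=\tau(M\Pi e^{-H'})\), and \(M\Pi=\pm\ii(\Gamma\gamma_0)\theta(\Gamma'\gamma_0)\). So it is enough to treat \(H'\), with even \(\Gamma\) and \(\Gamma'\).

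Finally, write \(H'=(H'+H'^*)/2\). This replaces \(K\) by \((K+K^*)/2\), and each term \(O\theta(O)\) by
\[
 \tfrac12O\theta(O)+\tfrac12O^*\theta(O^*).
\]
The operator \(O^*\) is again a product of two linear forms. The new instance is reduced, and the same \(\Lambda\) is valid for it. Theorem~\ref{thm:reduced} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
We use the Majorana representation of \cite{LJY15,Wei}. Write \(c_a=(\gamma_a+\ii\eta_a)/2\) if \(\chi_a=1\), and \(c_a=(\eta_a+\ii\gamma_a)/2\) if \(\chi_a=-1\). Direct expansion gives, for \(a\ne b\),
\[
 \chi_a(n_a-\tfrac12)=\tfrac\ii2\gamma_a\theta(\gamma_a),\qquad
 \chi_a\chi_b(n_a-\tfrac12)(n_b-\tfrac12)=\tfrac14\gamma_a\gamma_b\,\theta(\gamma_a\gamma_b).
\]
If \(\chi_a=1\) and \(\chi_b=-1\), it also gives
\[
 c_a^*c_b+c_b^*c_a=\tfrac\ii2\gamma_a\gamma_b+\theta\bigl(\tfrac\ii2\gamma_a\gamma_b\bigr).
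\]
Thus \(H\) has the form \eqref{eq:H}, with couplings \(J_{ab}=|V_{ab}|/4\) and \(B_a=h_a/2\).
\end{proof}

\section{The Rank Barrier and a Hurwitz-Stable Conjecture}\label{sec:limits}

Up to an additive constant, a product of two linear forms is a quadratic operator whose skew coefficient matrix has rank at most two. If the \(O_k\) are allowed to be general quadratic operators, the expansion of Section~\ref{sec:traces} still has nonnegative weights. The problem nevertheless becomes hard at rank four.

\begin{proposition}[Vertices of rank four]\label{prop:hard}
Allow each \(O_k\) in \eqref{eq:H} to be a sum of two products of linear forms. Then it is NP-hard to find the ground energy within additive error \(1\), even when \(K=0\), all \(B_k=0\), and all \(J_k=1\). Consequently, Theorem~\ref{thm:main}(a) does not extend to this class unless \(\mathrm{NP}=\mathrm{RP}\).
\end{proposition}

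\begin{proof}
Given a graph, assign to each edge \(ab\) the operator \(O_{ab}=\gamma_{2a-1}\gamma_{2a}-\gamma_{2b-1}\gamma_{2b}\). The involutions \(x_a=-\ii\gamma_{2a-1}\gamma_{2a}\) and \(y_a=\theta(x_a)\) commute. Every pattern of signs occurs among their joint eigenvalues, since all their nonempty products are traceless. In these variables,
\[
 H=-\sum_{ab}(x_a-x_b)(y_a-y_b).
\]
Each product is at most \(\frac12(x_a-x_b)^2+\frac12(y_a-y_b)^2\), with equality when \(x=y\). The ground energy is therefore \(-4\) times the size of a maximum cut. As noted after Theorem~\ref{thm:main}, approximating the partition function at \(\beta=O(n)\) would determine it.
\end{proof}

Anari conjectured that his results extend from skew-determinantal measures to Hurwitz-stable measures on one parity class \cite{Anari}. These are the measures whose generating polynomial has no zero when every variable has positive real part. We do not settle his conjectures. Our proof uses the complex amplitudes \(\psi\), and not only the weights \(|\psi|^2\). The statement of Theorem~\ref{thm:cov}, however, involves only the weights, which suggests the following paired version.

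\begin{conjecture}[Hurwitz-stable paired mixing]
Theorem~\ref{thm:cov} holds, with \(N(N+\rho)\) replaced by a fixed polynomial in \(N\) and \(\rho\), for every nonnegative weight on the even subsets of \([2N]\) that has \(W_0>0\) and a Hurwitz-stable generating polynomial.
\end{conjecture}

\end{document}
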